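\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Persistence of compact orbits \\ and a result on finite differences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth actions of $\RR^n$ on manifolds of any dimension
and ask when a compact orbit must exist, or must survive a perturbation.
We prove that an isolated set of periodic orbits of one flow of the action
contains a compact orbit of the whole action
whenever its Fuller index is nonzero.
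Likewise, if a map commutes with the action,
each isolated set of its fixed points with nonzero index
contains a fixed point of the action.
No nondegeneracy is assumed.
As a consequence, Seifert's stability theorem extends to commuting
vector fields. It also extends, in every codimension, to those perturbations
of the compact action on a principal $\TT^n$-bundle
which keep a $\TT^{n-1}$ symmetry.

The proofs rest on an estimate for finite differences
along orbits of slowly varying maps.
\end{abstract}

\section{Introduction}
\label{section:intro}

Let $N$ be a manifold of dimension $d$ and let $D = \RR^n$, $n \ge 1$.
Manifolds have no boundary and smooth means $C^\infty$.
Let $\theta$ be a smooth action of $D$ on $N$.
For $a \in D$, write $\theta^a$ for the corresponding diffeomorphism
and $X_a$ for the vector field with flow $t \mapsto \theta^{ta}$.
A \textit{circle orbit} is a compact orbit of $\theta$ of dimension one.

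Given a smooth map $h: N \to N$, a \textit{block} of fixed points
is a compact and relatively open subset of the fixed point set of $h$.
A block has a fixed point index, which is an integer.
Similarly, given a complete vector field $X$ with flow $\varphi^t$, set
\[ \Pi(X) = \{ (x,\tau) \in N \times (0,\infty) \;:\;
X(x) \ne 0, \ \varphi^\tau(x) = x \}. \]
A \textit{block} of periodic orbits is a compact and relatively open
subset $K \subset \Pi(X)$.
If we replace $X$ by a generic nearby field,
$K$ is replaced by finitely many nondegenerate periodic orbits $\gamma$,
each with a specified period $\tau$.
Let $\nu_\gamma$ be the quotient of $\tau$ by the least period of $\gamma$,
and let $P_\gamma$ be the linearized Poincar\'e map for the period $\tau$.
The \textit{Fuller index} of $K$ is the rational number
\begin{equation}
\label{eq:fuller}
i(K) = \sum_\gamma \frac{\sgn \det(I - P_\gamma)}{\nu_\gamma}.
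\end{equation}
Fuller \cite{Fuller} proved that $i(K)$ does not depend on the generic field.
He also proved that it is constant along a homotopy of vector fields
as long as no periodic orbit meets the boundary of a fixed
isolating neighborhood in $N \times (0,\infty)$.

These indices are invariants of a single map or of a single flow.
Our main result says that they also detect orbits of the whole action.

\begin{theo}
\label{theo:index}
Let $\theta$ be a smooth action of $D = \RR^n$ on a manifold $N$.
\begin{enumerate}
\item Let $h: N \to N$ be a smooth map which commutes with every $\theta^a$.
Every block of fixed points of $h$ with nonzero index
contains a fixed point of $\theta$.
\item Let $w \in D$.
Every block of periodic orbits of $X_w$ with nonzero Fuller index
contains a circle orbit of $\theta$.
\end{enumerate}
\end{theo}

An isolated fixed point, or an isolated periodic orbit,
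is obviously preserved by $\theta$.
The content of the theorem is in the degenerate case.
This case cannot be avoided by the usual perturbation argument,
which destroys commutativity.

We now turn to \textit{compact} actions, those whose orbits are all compact.
For locally free compact actions of codimension one,
Saldanha \cite{stable} and Moreira and Saldanha \cite{MS}
determine when all orbits near a given one remain compact
after a $C^k$-small perturbation.
The answer depends on how the isotropy lattice varies from orbit to orbit.
When the lattice is constant, noncompact orbits can always be created,
in any positive codimension.
The question which remains, going back to Seifert \cite{Seifert},
is whether at least one compact orbit survives.

Let $M \to B$ be a principal $\TT^n$-bundle over a closed connected
manifold, with fixed Riemannian metrics on $M$ and $B$.
Let $Y_1, \ldots, Y_n$ be the generators of the principal action.
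A \textit{$\delta$-$C^k$ perturbation} is the action of $\RR^n$
generated by smooth commuting fields $\tilde X_1, \ldots, \tilde X_n$
with $\|\tilde X_j - Y_j\|_{C^k} < \delta$.
As in \cite{MS}, it is \textit{homogeneous}
if the fields $\tilde X_j$ are invariant under $\TT^n$.

\begin{theo}
\label{theo:seifert}
Let $M \to B$ be as above and let $\TT' \subset \TT^n$
be a subtorus of dimension $n-1$.
Then the three statements below are equivalent.
\begin{enumerate}
\item The Euler characteristic $\chi(B)$ is nonzero.
\item For every $\rho > 0$ there is $\delta > 0$ such that
every $\delta$-$C^0$ perturbation whose generators are invariant under $\TT'$
has a compact orbit whose projection to $B$ has diameter less than $\rho$.
\item For every $\rho > 0$ there are $k$ and $\delta > 0$ such that
every homogeneous $\delta$-$C^k$ perturbation has such an orbit.
\end{enumerate}
\end{theo}

For $n = 1$ the subtorus is trivial and we recover
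the theorem of Seifert, in the form given by Fuller.

\begin{remark}
\label{remark:product}
For $M = \TT^n \times B$ no smallness is needed,
and the lattice may vary as it does in \cite{MS}.
Assume $\chi(B) \ne 0$ and consider any smooth foliation by
$n$-dimensional leaves which is transverse to the factors $\{y\} \times B$
and invariant under translation of $y_1, \ldots, y_{n-1}$.
It is spanned by commuting fields $Y_i + V_i(y_n,\cdot)$,
with $V_i$ tangent to $B$.
The return map $h: B \to B$ of $Y_n + V_n$
has Lefschetz number $\chi(B)$.
It commutes with the flows of the commuting fields $V_i(0,\cdot)$, $i < n$.
Theorem~\ref{theo:index} gives a common fixed point,
and the leaf through that point is a graph over $\TT^n$.
\end{remark}

\begin{example}
\label{example:hopf}
Let $N \to B$ be a principal circle bundle over a closed manifold
with $\chi(B) \ne 0$,
and let $X$ be $C^0$-close to the generator.
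By Theorem~\ref{theo:index} and Lemma~\ref{lemma:circle},
every smooth action of $\RR^n$ which has $X$ as one of its generators
has a circle orbit close to a fiber.
The other generators need not be small.
In particular, no vector field $C^0$-close to the Hopf field
on an odd sphere belongs to a smooth locally free action of $\RR^2$.
Few fibers need survive:
the fields $(iz_1,iz_2)$ and $(iz_1,-iz_2)$ on $\Ss^3$
generate an action with exactly two circle orbits.
\end{example}

\begin{example}
\label{example:torus}
A smooth self-map of a closed manifold which commutes with a nowhere zero
smooth vector field has Lefschetz number zero, and so do all its iterates.
Its Nielsen number is also zero, since Nielsen classes are blocks.
If $h: \TT^d \to \TT^d$ is homotopic to a linear map $A$,
every smooth action of $\RR^n$ which commutes with $h$
has at least $|\det(I-A)|$ fixed points, although $\chi(\TT^d) = 0$.
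\end{example}

\begin{example}
\label{example:sharp}
In the first item of Theorem~\ref{theo:index}
the action cannot be replaced by a second map:
half turns of $\Ss^2$ about perpendicular axes commute
and have no common fixed point.
It is also not enough that $h$ normalize the action.
The doubling map of the circle has Lefschetz number $-1$
and normalizes the rotations.
\end{example}

\begin{remark}
\label{remark:earlier}
The closest earlier results are in low dimension.
When $B$ is a surface, Bonatti \cite{B89,B90} proved
a conjecture of Rosenberg which gives the conclusion of
Theorem~\ref{theo:seifert} for all $C^1$-small perturbations,
with no symmetry assumption.
In higher codimension, persistence is known for fibers
with first Betti number one (see \cite{BH}),
and under cohomological nondegeneracy conditions \cite{Stowe}
which fail here.
If $h$ lies in a flow commuting with $\theta$,
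the first item of Theorem~\ref{theo:index} concerns common zeros
of vector fields.
That question was studied on surfaces by Lima \cite{Lima},
for analytic fields up to dimension four by Bonatti \cite{B92},
and in dimension three in \cite{BS,ABS}.
Our interest here is in closed orbits,
whose return maps in general belong to no flow.

We do not know whether the invariance under $\TT'$ can be removed
from Theorem~\ref{theo:seifert}.
Rosenberg's problem for arbitrary smooth perturbations
in higher codimension is therefore not settled here;
see Bonatti's questions in \cite{list}.
\end{remark}

The two items of Theorem~\ref{theo:index} are treated together,
by allowing parameters in the fixed point problem.
Let $E$ be an oriented vector space of dimension $e \ge 0$
and let $F: N \times E \to N$ be continuous.
A \textit{solution} is a pair $(x,\tau)$ with $F(x,\tau) = x$.
Let $U \subset N \times E$ be open, with compact closure
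and with no solution on its boundary.
Approximate $F$ by a smooth map for which, at each solution in $U$,
\begin{equation}
\label{eq:onto}
T_xN \oplus E \to T_xN, \qquad
(\xi,\dot\tau) \mapsto \xi - dF(\xi,\dot\tau)
\end{equation}
is onto.
The solutions in $U$ then form a closed manifold of dimension $e$,
which inherits an orientation from $E$ through \eqref{eq:onto}.
Let $I(F,U) \in H_e(U;\ZZ)$ be its homology class.
By the standard cobordism argument, this class is well defined
and does not change under $C^0$-small perturbations of $F$ on $\overline U$.
We call $U$ \textit{essential} if $I(F,U) \ne 0$.
In this case every open subset of $U$ containing all the solutions in $U$
is also essential.
For $e = 0$, the sum of the coefficients of $I(F,U)$
is the fixed point index.

The following result involves no commutativity.
It says that when a map with an essential set varies slowly,
some orbit moves slowly, to any prescribed order.
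Moreover, this orbit depends on the parameters in a controlled way.
We write $\Delta x_j = x_{j+1} - x_j$.

\begin{prop}
\label{prop:slow}
Let $N \subset \RR^L$ be a properly embedded submanifold,
let $G: N \times E \times D \to N$ be smooth
and let $U$ be essential for $F = G(\cdot,\cdot,0)$.
Fix $m \ge 1$ and $\sigma \in (0,1)$.
For $\epsilon > 0$,
\[ z = (x_0,\tau_0,\ldots,\tau_{m-1}) \in N \times E^m, \qquad
c = (c_0,\ldots,c_{m-1}) \in D^m, \]
define $x_1, \ldots, x_m$ as functions of $(z,c)$ by
\begin{equation}
\label{eq:orbit}
w_j = \sum_{0 \le l < m} \binom{j}{l} \epsilon^l c_l, \qquad
x_{j+1} = G(x_j,\tau_j,w_j).
\end{equation}
For every sufficiently small $\epsilon$ there exist a point $(z,c)$
with $(x_0,\tau_0) \in U$ and a linear map $T: D^m \to T_z(N \times E^m)$
such that, at this point,
\begin{align}
\label{eq:slow}
|\Delta^j x_0| &\le \epsilon^{j-\sigma}, && 1 \le j \le m, \\
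\label{eq:tame}
|d(\Delta^j x_0)(Tv,v)| &\le \epsilon^{j-\sigma} |v|,
&& 0 \le j \le m, \quad v \in D^m.
\end{align}
\end{prop}

For commuting maps, the effects of varying $w_0, w_1, \ldots$
add up along the orbit.
Their sum is larger than \eqref{eq:tame} allows, by a factor close to
$1/\epsilon$, unless the action is nearly stationary at $x_0$
(modulo the directions in $E$).
This is how Theorem~\ref{theo:index} will follow.

Section~\ref{section:fd} recalls some facts about finite differences and
semialgebraic sets and proves Proposition~\ref{prop:slow}.
Its main ingredient is a Sard type lemma, proved by Yomdin's method
of polynomial approximation \cite{Yomdin,YC}.
Section~\ref{section:proof} starts with the easy implications of
Theorem~\ref{theo:seifert}, then proves Theorem~\ref{theo:index}
and deduces the remaining implication.
The reduction of the second item of Theorem~\ref{theo:index}
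to a homological statement uses a construction of Fuller \cite{Fuller}.

\section{Finite differences}
\label{section:fd}

Throughout, $C$ denotes a positive constant which does not depend on
$\epsilon$ and may change from line to line.

The polynomial of degree at most $m$ which takes the values
$x_0, \ldots, x_m$ at the points $0, \ldots, m$ is
\begin{equation}
\label{eq:newton}
\gamma(s) = \sum_{0 \le j \le m} \binom{s}{j} \Delta^j x_0.
\end{equation}
If $u$ is a smooth real function and $u_j = u(j)$,
the mean value theorem for divided differences gives
\begin{equation}
\label{eq:mvt}
\Delta^j u_0 = u^{(j)}(\zeta) \quad \textrm{for some } \zeta \in [0,j].
\end{equation}

\begin{lemma}
\label{lemma:product}
Let $\lambda: \RR^L \to (\RR^L)^\ast$ be smooth with compact support
and let $\epsilon, \sigma \in (0,1)$.
Assume that $x_j, \xi_j \in \RR^L$ satisfy
\[ |\Delta^j x_0| \le \epsilon^{j-\sigma} \quad (1 \le j \le m), \qquad
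|\Delta^j \xi_0| \le \epsilon^{j-\sigma} \quad (0 \le j \le m). \]
Then $u_j = \lambda(x_j)\xi_j$ satisfies
$|\Delta^j u_0| \le C \epsilon^{j-(m+1)\sigma}$ for $0 \le j \le m$,
where $C$ depends only on $\lambda$ and $m$.
\end{lemma}

\begin{proof}
Let $\gamma(s)$ and $\xi(s)$ be the interpolating polynomials.
By \eqref{eq:newton}, on $[0,m]$ we have
$|\gamma^{(l)}| \le C\epsilon^{l-\sigma}$ for $l \ge 1$ and
$|\xi^{(l)}| \le C\epsilon^{l-\sigma}$ for $l \ge 0$.
Set $u(s) = \lambda(\gamma(s))\xi(s)$.
Each term in the expansion of $u^{(j)}$ is a derivative of $\lambda$
applied to at most $j$ derivatives of $\gamma$ of positive order
and to one derivative of $\xi$.
The orders of these derivatives of $\gamma$ and $\xi$ add up to $j$.
Thus $|u^{(j)}| \le C\epsilon^{j-(j+1)\sigma}$, and \eqref{eq:mvt} applies.
\end{proof}

\begin{remark}
\label{remark:sa}
A \textit{family} is the collection of fibers of one semialgebraic set
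over a space of real parameters.
We use the following standard facts;
see \cite[Chapters 2, 3, 6 and 7]{vdD} for (a)--(c)
and \cite[Chapter 5]{YC} for (d).
\begin{enumerate}
\item[(a)] Sets defined by a fixed first order formula in polynomial
inequalities, with arbitrary real coefficients, form a family.
\item[(b)] If $S \subset \RR^q \times \RR^P$ ranges over a family
and $A \subset \RR^P$ is its projection,
there are maps $z: A \to \RR^q$ with $(z(c),c) \in S$
whose graphs form a family.
\item[(c)] Let the graph of $g: A \to \RR$ range over a family.
Then $g$ is $C^1$ on an open subset of $\RR^P$ of full measure in $A$.
On each line parallel to an axis,
$A$ splits into a bounded number of points and intervals
on which $g$ is continuous and monotone.
By Fubini's theorem, if $A$ is contained in a fixed cube then
$\int_A |\nabla g| \le C \sup |g|$.
\item[(d)] Let $A$ range over a family of subsets of a fixed cube in $\RR^P$.
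The boundary of $A$ has dimension less than $P$
and meets at most $C r^{1-P}$ cubes of a grid of side $r \le 1$.
\end{enumerate}
\end{remark}

\begin{lemma}
\label{lemma:sard}
Let $Z$ be a compact subset of a Riemannian manifold $\hat N$,
let $Q \subset \RR^P$ be a closed cube,
and let $\mu > 0$ and $0 < \alpha < 1/2$.
For $\epsilon \in (0,1)$, let $J = J_\epsilon$ be a smooth map from
$\hat N \times \RR^P$ to a fixed Euclidean space, with $|J| \ge 1$.
Assume that, for every $k$, the maps $\epsilon^\mu J_\epsilon$ are
uniformly bounded in $C^k$ on compact sets.

Then, for every sufficiently small $\epsilon$, there is a cube
$Q_\epsilon \subset Q$ of side at least $\epsilon^{1/2}$
with the following property.
For every $(z,c) \in Z \times Q_\epsilon$
there is a linear map $T: \RR^P \to T_z\hat N$ such that,
for all $v \in \RR^P$,
\begin{equation}
\label{eq:lift}
|Tv| \le \epsilon^{-\alpha}|v|, \qquad
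|dJ(z,c)(Tv,v)| \le \epsilon^{-\alpha} \, |J(z,c)| \, |v|.
\end{equation}
\end{lemma}

\begin{proof}
Cover $Z$ by finitely many coordinate cubes $[0,1]^q$, $q = \dim \hat N$,
and work in these coordinates.
Set $\beta = \alpha/(4(q+P))$.
Divide the products $[0,1]^q \times Q$ into closed boxes
of diameter at most $C\epsilon^\beta$,
using at most $C\epsilon^{-\alpha/4}$ boxes in all.
Fix $k$ with $\beta k \ge \mu + 2$.
In each box let $\tilde J$ be the Taylor polynomial of $J$ of degree $k$
at the center. For small $\epsilon$ we have, on the box,
\begin{equation}
\label{eq:taylor}
\|J - \tilde J\|_{C^1} \le C \epsilon^{-\mu+\beta k} \le \epsilon,
\qquad \frac12 \le |\tilde J| \le C\epsilon^{-\mu}.
\end{equation}

Set $\Lambda = \epsilon^{-\alpha/2}$.
Given a box and an integer $l$, let $S$ be the set of points $(z,c)$
of the box at which $2^l \le |\tilde J| \le 2^{l+1}$
and at which there is \textit{no} linear map $T$ satisfying
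\begin{equation}
\label{eq:good}
|Tv| \le \Lambda |v|, \qquad
|d\tilde J(Tv,v)| \le 2^l \Lambda |v| \qquad (v \in \RR^P).
\end{equation}
By \eqref{eq:taylor}, at most $C\epsilon^{-\alpha/4}\log(1/\epsilon)$
of these sets are nonempty.
By (a), they all belong to one family, which does not depend on $\epsilon$.

Let $A \subset Q$ be the projection of $S$ and choose $z(c)$ as in (b).
The map
\[ g(c) = \left( z(c), \, 2^{-l} \tilde J(z(c),c) \right), \qquad c \in A, \]
is bounded by a constant, and its graph belongs to a fixed family.
By (c) we have $\int_A \|dg\| \le C$.
On the other hand, $\|dg(c)\| > \Lambda$ at almost every $c \in A$,
since otherwise $T = dz(c)$ would satisfy \eqref{eq:good} at $(z(c),c) \in S$.
The volume of $A$ is therefore at most $C/\Lambda$.

Divide $Q$ into equal closed cubes of side
$r \in [\epsilon^{1/2}, 2\epsilon^{1/2}]$.
A cube which meets $A$ is either contained in $A$ or meets its boundary.
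By (d), the proportion of cubes which meet $A$
is at most $C(\Lambda^{-1} + r)$.
The proportion of cubes which meet at least one of the sets $A$
is thus at most
\[ C \epsilon^{-\alpha/4} \log(1/\epsilon)
\left( \epsilon^{\alpha/2} + \epsilon^{1/2} \right), \]
which tends to zero.
Let $Q_\epsilon$ be a cube which meets none of them.

A point of $Z \times Q_\epsilon$ lies in some box and satisfies
$2^l \le |\tilde J| \le 2^{l+1}$ for some $l$.
It does not belong to the corresponding set $S$,
so \eqref{eq:good} holds there for some $T$.
By \eqref{eq:taylor},
\[ |dJ(Tv,v)| \le \left( 2^l\Lambda + \epsilon(\Lambda+1) \right) |v|
\le C \Lambda \, |J| \, |v|. \]
Returning to the Riemannian metric costs a constant factor,
and $C\Lambda \le \epsilon^{-\alpha}$ for small $\epsilon$.
\end{proof}

The maps $T$ given by Lemma~\ref{lemma:sard}
need not depend continuously on the point.
Convexity allows us to integrate them nevertheless.

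\begin{lemma}
\label{lemma:transport}
In the setting of Lemma~\ref{lemma:sard},
let $Z_0$ be a compact subset of the interior of $Z$ and let $C_0 > 0$.
If $\epsilon$ is sufficiently small and $c, c' \in Q_\epsilon$ satisfy
$|c - c'| \le C_0\epsilon$,
there is a continuous map $\psi: Z_0 \to Z$ such that, for all $z \in Z_0$,
\[ \operatorname{dist}(\psi(z),z) \le C\epsilon^{1-\alpha}, \qquad
|J(\psi(z),c) - J(z,c')| \le C\epsilon^{1-\alpha} \, |J(\psi(z),c)|. \]
\end{lemma}

\begin{proof}
Set $v = c - c'$ and $c(t) = c' + tv \in Q_\epsilon$, $0 \le t \le 1$.
For each $(z,t) \in Z \times [0,1]$, the vector $W = Tv$
given by Lemma~\ref{lemma:sard} at $(z,c(t))$ satisfies
\[ |W| < 2C_0\epsilon^{1-\alpha}, \qquad
|dJ(z,c(t))(W,v)| < 2C_0\epsilon^{1-\alpha} \, |J(z,c(t))|. \]
These conditions are open, and they are convex in $W$.
A partition of unity therefore gives a smooth time dependent vector field
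$W_t$ which satisfies them on all of $Z \times [0,1]$.
For small $\epsilon$, a trajectory $z(t)$ with $z(0) \in Z_0$
stays in $Z$ up to time $1$. Set $\psi(z(0)) = z(1)$.
The first estimate is clear.
The function $f(t) = J(z(t),c(t))$ satisfies
$|f'| \le 2C_0\epsilon^{1-\alpha}|f|$.
Hence $|f(t)| \le 2|f(1)|$ on $[0,1]$, and the second estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Let $\hat N = N \times E^m$.
For $c \in D^m$ define the shift $S_c: \hat N \times E \to \hat N$ by
\[ S_c(x_0,\tau_0,\ldots,\tau_{m-1};\tau_m) =
(G(x_0,\tau_0,c_0),\tau_1,\ldots,\tau_m). \]
Let $\hat U \subset \hat N \times E$ be the open set
defined by $(x_0,\tau_0) \in U$ and $|\tau_{j+1} - \tau_j| < 1$,
$0 \le j < m$.
The equation $S_0(z;\tau_m) = z$ reads
\[ F(x_0,\tau_0) = x_0, \qquad \tau_{j+1} - \tau_j = 0 \quad (0 \le j < m). \]
It has no solution on the boundary of $\hat U$.
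Taking the differences $\tau_{j+1} - \tau_j$ as coordinates,
we see that the projection $\hat U \to U$ sends
$I(S_0,\hat U)$ to $\pm I(F,U)$.
Thus $\hat U$ is essential for $S_0$.
Consequently there is $\rho > 0$ such that every continuous map
which is $\rho$-close to $S_0$ on the closure of $\hat U$
has a solution in $\hat U$.

Let $Q \subset D^m$ be a cube centered at $0$, so small that
$S_c$ is $\rho/2$-close to $S_0$ on this closure for all $c \in Q$.
Let $Z_0 \subset \hat N$ be a compact set containing $S_c(\hat U)$
for all $c \in Q$, and let $Z$ be a compact neighborhood of $Z_0$.
Set
\[ \alpha = \frac{\sigma}{2m+2}, \qquad \kappa = \epsilon^{1-2\alpha}, \qquad
J(z,c) = \left( 1, \, x_0, \, \frac{\Delta x_0}{\kappa}, \, \ldots, \,
\frac{\Delta^m x_0}{\kappa^m} \right). \]
Each $x_j$ is a fixed smooth function of $z$ and $w_0, \ldots, w_{m-1}$,
and the $w_j$ are linear in $c$ with bounded coefficients.
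Hence Lemma~\ref{lemma:sard} applies, with $\mu = m$.

Let $c$ be the center of $Q_\epsilon$.
Define $c'_l = c_l + \epsilon c_{l+1}$, with $c_m = 0$.
Then $|c - c'| \le C\epsilon$,
so $c' \in Q_\epsilon$ for small $\epsilon$.
Take $\psi$ from Lemma~\ref{lemma:transport}.
For small $\epsilon$ the map $\psi \circ S_c$ is $\rho$-close to $S_0$.
There is therefore $(z;\tau_m) \in \hat U$ with
\[ z = \psi(z'), \qquad z' = S_c(z;\tau_m). \]
In particular $(x_0,\tau_0) \in U$ and $z \in Z$.

Use \eqref{eq:orbit} with $j = m$ to define $w_m$ and $x_{m+1}$.
By Pascal's rule, the sequence associated with $c'$ is $w_1, w_2, \ldots$.
The orbit associated with $(z',c')$ is thus $x_1, \ldots, x_{m+1}$, and
\[ J(z',c') - J(z,c) =
\left( 0, \, \Delta x_0, \, \frac{\Delta^2 x_0}{\kappa}, \, \ldots, \,
\frac{\Delta^{m+1} x_0}{\kappa^m} \right). \]
After division by $\kappa$, this vector contains all the entries of
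$J(z,c)$ except the first two, which are bounded.
Lemma~\ref{lemma:transport} now gives
\[ |J(z,c)| \le C + \kappa^{-1} |J(z',c') - J(z,c)|
\le C + C\epsilon^{\alpha} |J(z,c)|. \]
For small $\epsilon$ we conclude that $|J(z,c)| \le C$.

Let $T$ be the map given by Lemma~\ref{lemma:sard} at $(z,c)$.
For $0 \le j \le m$ we have
\[ |\Delta^j x_0| \le C\kappa^j, \qquad
|d(\Delta^j x_0)(Tv,v)| \le C\epsilon^{-\alpha}\kappa^j |v|. \]
Since $(2m+1)\alpha < \sigma$,
these imply \eqref{eq:slow} and \eqref{eq:tame} for small $\epsilon$.
\end{proof}

\section{Proof of Theorems~\ref{theo:index} and \ref{theo:seifert}}
\label{section:proof}

We first dispose of the easy parts of Theorem~\ref{theo:seifert}.
Statement 2 implies statement 3, with $k = 0$.

\begin{prop}
\label{prop:3to1}
In Theorem~\ref{theo:seifert}, statement 3 implies statement 1.
\end{prop}

\begin{proof}
If $\chi(B) = 0$, there is a nowhere zero smooth vector field $V$ on $B$.
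By compactness, all its orbits have diameter at least some $\rho > 0$.
Let $\hat V$ be its horizontal lift for a $\TT^n$-invariant connection.
The fields $Y_1 + t\hat V, Y_2, \ldots, Y_n$ commute and are invariant
under $\TT^n$. They converge to the $Y_j$ in every $C^k$ as $t \to 0$.
For $t \ne 0$, each orbit of the corresponding action
projects onto an orbit of $V$. Thus statement 3 fails.
\end{proof}

The next proposition is the only place where commutativity is combined
with the estimates of Section~\ref{section:fd}.

\begin{prop}
\label{prop:tangent}
Let $\theta$ be a smooth action of $D$ on $N$,
let $h: N \to N$ be a smooth map commuting with $\theta$
and let $E \subset D$ be an oriented subspace.
Let $U$ be essential for
\[ F: N \times E \to N, \qquad F(x,\tau) = \theta^\tau(h(x)), \]
and let $K_0 \subset N$ be the projection of the set of solutions in $U$.
Assume that the linear map $E \to T_xN$, $\tau \mapsto X_\tau(x)$,
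is injective for all $x \in K_0$.
Then there exists $x \in K_0$ such that
\[ X_a(x) \in \{ X_\tau(x) : \tau \in E \}
\quad \textrm{for all } a \in D. \]
\end{prop}

\begin{proof}
Embed $N$ properly in some $\RR^L$, and assume that the conclusion fails.
Then, for each point of $K_0$, there is a unit vector $a \in D$ such that
$\tau \mapsto X_\tau$ is injective on $E \oplus \RR a$ at that point,
and hence nearby.
We may therefore find a neighborhood $O \subset N$ of the point
and a compactly supported smooth map $\lambda: \RR^L \to (\RR^L)^\ast$ with
\begin{equation}
\label{eq:lambda}
\lambda(y) X_a(y) = 1, \qquad \lambda(y) X_\tau(y) = 0
\qquad (y \in O, \ \tau \in E).
\end{equation}
Cover the compact set $K_0$ by finitely many such neighborhoods.
After shrinking $U$, which remains essential, there is $r > 0$
with the following property:
if $(x,\tau) \in U$, the points of $N$ within Euclidean distance $r$ of $x$
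all lie in one of these neighborhoods.

Apply Proposition~\ref{prop:slow} with
\[ G(x,\tau,w) = \theta^{\tau+w}(h(x)), \qquad
m = d+1, \qquad \sigma = \frac{1}{2m+2}, \]
obtaining $z$, $c$ and $T$.
By \eqref{eq:slow}, for small $\epsilon$ the points $x_0, \ldots, x_m$
lie in one of our neighborhoods $O$.
Take the corresponding $a$ and $\lambda$.

For $p = (p_0,\ldots,p_{m-1}) \in \RR^m$,
set $v = (p_0a,\ldots,p_{m-1}a) \in D^m$ and write
\[ Tv = (\xi_0,\dot\tau_0,\ldots,\dot\tau_{m-1}) \in T_{x_0}N \times E^m. \]
The vector $\xi_0$ depends linearly on $p$ and $m > d$.
We may thus choose a unit vector $p$ for which $\xi_0 = 0$.
Let $\xi_j$ and $\dot w_j$ be the derivatives of $x_j$ and $w_j$
in the direction $(Tv,v)$. By \eqref{eq:orbit},
\[ \dot w_j = \Big( \sum_{0 \le l < m} \binom{j}{l}\epsilon^l p_l \Big) a,
\qquad
\xi_{j+1} = d(\theta^{\tau_j+w_j} \circ h)(x_j) \, \xi_j
+ X_{\dot\tau_j + \dot w_j}(x_{j+1}). \]
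By commutativity, the derivative of $\theta^{\tau_j+w_j} \circ h$
takes $X_b(x_j)$ to $X_b(x_{j+1})$ for every $b \in D$.
Since $\xi_0 = 0$, induction gives
\[ \xi_j = X_{b_j}(x_j), \qquad
b_j = \sum_{0 \le i < j} (\dot\tau_i + \dot w_i). \]
Set $u_j = \lambda(x_j)\xi_j$.
By \eqref{eq:lambda} the terms $\dot\tau_i$ do not contribute, and
\[ u_j = \sum_{0 \le l < m} \binom{j}{l+1} \epsilon^l p_l
\qquad (0 \le j \le m). \]
In other words, $\Delta^{l+1} u_0 = \epsilon^l p_l$ for $0 \le l < m$.

On the other hand, \eqref{eq:slow} and \eqref{eq:tame}
are precisely the hypotheses of Lemma~\ref{lemma:product}.
As $(m+1)\sigma = 1/2$, that lemma gives
\[ \epsilon^l |p_l| = |\Delta^{l+1} u_0| \le C\epsilon^{l+1/2}
\qquad (0 \le l < m). \]
Only finitely many maps $\lambda$ occur,
so $C$ is independent of $\epsilon$.
Hence $1 = |p| \le C\epsilon^{1/2}$, which is false for small $\epsilon$.
\end{proof}

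A block of periodic orbits with nonzero Fuller index
need not give an essential set in $N \times \RR$:
in the Hopf case the relevant homology group vanishes.
Fuller's remedy is to follow several points of the orbit at once.
We include the argument, since we need to know
that it is compatible with the action.

For a prime $\ell$, let $N_\ell$ be the manifold of
$\ell$-tuples of distinct points of $N$, modulo cyclic permutations.
Every flow on $N$ acts diagonally on $N_\ell$.
The cyclic covering defines a class $\omega \in H^1(N_\ell;\ZZ/\ell)$.
We normalize it to take the value $1$ on a loop
which lifts to a path from $(x_0,\ldots,x_{\ell-1})$
to $(x_1,\ldots,x_{\ell-1},x_0)$.

\begin{lemma}[Fuller]
\label{lemma:fuller}
Let $X$ be a complete smooth vector field on $N$, with flow $\varphi^t$,
and let $K$ be a block of periodic orbits with $i(K) \ne 0$.
For every sufficiently large prime $\ell$, the set
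\[ K_\ell = \left\{ \left(
[x, \varphi^{t}(x), \ldots, \varphi^{(\ell-1)t}(x)], \, t \right)
\;:\; (x,\ell t) \in K \right\} \subset N_\ell \times \RR \]
is the set of solutions in some essential open set
for the map $F(y,t) = \varphi^t(y)$.
\end{lemma}

\begin{proof}
The field $X$ does not vanish on the compact projection of $K$.
The multiplicities $\nu$ of the periodic orbits near $K$
are therefore bounded, uniformly for all fields $C^1$-close to $X$.
Take $\ell$ larger than this bound and than the absolute value of the
numerator of $i(K)$. Then $i(K)$ defines a nonzero element of $\ZZ/\ell$.
Since $\ell$ is prime to the multiplicities,
the $\ell$ points in the definition of $K_\ell$ are distinct.

Consider a solution $(y,t)$ near $K_\ell$,
either for $X$ or for a nearby field.
The time $t$ map permutes cyclically the points $x_0, \ldots, x_{\ell-1}$
of $y$, and by continuity it takes $x_j$ to $x_{j+1}$.
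Thus $(x_0,\ell t)$ is periodic and close to $K$.
This shows that $K_\ell$ is the set of all solutions
in the closure of a small neighborhood $U$.
It also shows that, for a generic field close to $X$,
the solutions in $U$ form one circle $\Gamma$
for each orbit $\gamma$ in \eqref{eq:fuller}.

Let $\tau$ be the specified period of $\gamma$.
The least period of $\Gamma$ is the positive generator of
$(\tau/\ell)\ZZ + (\tau/\nu_\gamma)\ZZ$, which is $\tau/(\ell\nu_\gamma)$.
The loop traced in time $\tau/\ell$ goes $\nu_\gamma$ times around $\Gamma$,
and $\omega$ takes the value $1$ on it.
Hence $\omega$ takes the value $\nu_\gamma^{-1} \in \ZZ/\ell$
on $\Gamma$, oriented by the flow.

The derivative $R$ of the time $\tau/\ell$ map at a point of $\Gamma$
is a block cyclic matrix, and the product of its blocks
is the derivative of the time $\tau$ map at a point of $\gamma$. Therefore
\[ \det(I - sR) = (1 - s^\ell) \det(I - s^\ell P_\gamma). \]
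So $1$ is a simple eigenvalue of $R$, with the flow direction as eigenvector.
On the quotient by this direction,
the determinant of $I - R$ is $\ell \det(I - P_\gamma)$.
It follows that the map \eqref{eq:onto} is onto along $\Gamma$.
It also follows that the orientation induced on $\Gamma$
is the flow orientation multiplied by $\sgn\det(I - P_\gamma)$,
up to a sign which depends only on the dimension.
Adding over all $\gamma$, we get
\[ \langle \omega, I(F,U) \rangle = \pm i(K) \ne 0
\quad \textrm{in } \ZZ/\ell. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:index}]
For the first item, apply Proposition~\ref{prop:tangent} with $E = 0$
and with $U$ an isolating neighborhood of the block.
We obtain a point of the block at which every $X_a$ vanishes.

For the second item, let $K$ be the block and
take $\ell$ as in Lemma~\ref{lemma:fuller}, with $X = X_w$.
Apply Proposition~\ref{prop:tangent} to the diagonal action of $D$
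on $N_\ell$, with $h$ the identity and $E = \RR w$.
The injectivity hypothesis holds because $X_w \ne 0$
along the orbits in $K$.
We obtain a point of $K_\ell$ at which all the diagonal fields
are multiples of the diagonal field of $X_w$.
Looking at one coordinate, we find $(x,\tau) \in K$
with $X_a(x) \in \RR X_w(x)$ for all $a$.
The $\theta$-orbit of $x$ is then a connected manifold of dimension one
which contains the closed $X_w$-orbit of $x$. The two orbits coincide.
\end{proof}

It remains to return to compact actions.
The following computation is classical \cite{Fuller}.

\begin{lemma}
\label{lemma:circle}
Let $N \to B$ be a principal circle bundle over a closed manifold,
and let $Y$ be the generator, of period $1$.
If a smooth field $X$ is sufficiently $C^0$-close to $Y$,
its periodic orbits with period in $(1/2,3/2)$ form a block
of Fuller index $\pm\chi(B)$.
Their projections to $B$ have diameter at most $C\|X - Y\|_{C^0}$.
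\end{lemma}

\begin{proof}
By Gronwall's inequality, up to time $3/2$ the flow of $X$ is within
$C\|X - Y\|_{C^0}$ of the flow of $Y$.
Thus $X$ has no orbit of period $1/2$ or $3/2$,
and the same holds along the segment from $X$ to $Y$.
We therefore have a block, whose index does not depend on $X$.
The bound on the diameter is clear, as $Y$ is vertical.

To compute the index, take $X = Y + t\hat V$, with $t > 0$ small,
where $\hat V$ is the horizontal lift of a field $V$ on $B$
with nondegenerate zeros.
The periods of the nonconstant closed orbits of $V$ are bounded below.
So the block consists of the fibers over the zeros of $V$,
each with $\nu = 1$ and $P = \exp(t \, dV)$.
By the Poincar\'e--Hopf theorem,
the sum in \eqref{eq:fuller} is $(-1)^{\dim B}\chi(B)$.
\end{proof}

\begin{prop}
\label{prop:1to2}
In Theorem~\ref{theo:seifert}, statement 1 implies statement 2.
\end{prop}

\begin{proof}
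The quotient $N = M/\TT'$ is a principal circle bundle over $B$.
Choose $w \in \ZZ^n$ such that $\sum w_j Y_j$ projects
to its generator $Y$ of period $1$.
A $\delta$-$C^0$ perturbation $\tilde\theta$ with $\TT'$-invariant generators
induces a smooth action of $\RR^n$ on $N$,
for which $\|X_w - Y\|_{C^0} \le C\delta$.
By Lemma~\ref{lemma:circle} and the second item of Theorem~\ref{theo:index},
for small $\delta$ this action has a circle orbit
whose projection to $B$ has diameter at most $C\delta < \rho$.

The preimage of this circle in $M$ is a compact connected submanifold
of dimension $n$, invariant under $\tilde\theta$.
For small $\delta$ the fields $\tilde X_j$ are everywhere independent,
so every orbit contained in this submanifold is open in it.
The submanifold is therefore a single compact orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:seifert}]
Proposition~\ref{prop:1to2} gives $1 \to 2$,
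the implication $2 \to 3$ is immediate,
and Proposition~\ref{prop:3to1} gives $3 \to 1$.
\end{proof}

\end{document}
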